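\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{algorithm}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\argmin}{\operatorname*{argmin}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fn}[1]{\|#1\|_{\mathrm f}}

\begin{document}

\title{Transitivity in Nonlinear Factor Models for Network Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Agents with many friends in common tend to be linked. The common friends may make the link more valuable (transitivity), or the agents may be alike in unobserved ways (latent homophily). We show that one observation of a dense network tells these explanations apart. We add payoffs for common friends and popularity to the logit factor model, treat the factors as fixed effects, and estimate the transitivity parameter from the third moment of the spectrum of a residual matrix. With $N$ agents and $R$ bounded factors, the error is of order $R/\sqrt N$. The number of factors is unknown, their strength is arbitrary, and the strategic interactions can have either sign and any fixed size. The rate is minimax optimal for fixed $R$, and optimal up to a factor $\log^4N$ for all $R\le\sqrt N$. The estimator remains consistent under any fixed distribution of infinitely many bounded factors. We also estimate covariate coefficients and average partial effects.

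\bigskip
\noindent{\bfseries Keywords:} Network data, strategic network formation, transitivity, homophily, interactive fixed effects, exponential random graphs, minimax rates

\noindent{\bfseries JEL:} C13, C23, C31.
\end{abstract}

\section{Introduction}

Social and economic networks are clustered, and there are two standard explanations. Under the first, agents gain from links that close triangles. Under the second, links form independently, but similar agents attract each other along dimensions that the researcher does not see. The policy implications differ. An intervention that creates some links induces further links under the first explanation, and none under the second. Chen, Fern\'andez-Val and Weidner (2021) showed that a nonlinear factor model accounts for clustering in reduced form using a single snapshot of the network. Their model leaves out interactions between the links of different pairs, so it cannot say which explanation is at work. In this paper we put both mechanisms in the model and separate them.

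\medskip

The model is a logit for undirected links. Its index contains covariates, a factor structure, the popularity of the two agents, and the fraction of the population that are friends of both. The coefficient $\theta$ on the last variable measures transitivity. The network is drawn from the stationary distribution of a process of link revisions, and we observe it once. We do not restrict the relationship between the factors and the covariates.

\medskip

There is a good reason to expect that $\theta$ cannot be recovered. To first order, a dense network with strategic interactions looks like a network with independent links and latent types. The matrix of common friends is itself close to a factor structure, so the non-collinearity condition of the interactive effects literature can fail. Our starting point is that the two mechanisms affect different parts of the spectrum. A latent factor moves a few eigenvalues of the adjacency matrix. Transitivity also skews the whole bulk of small eigenvalues. This skewness is observable, and it takes about $\sqrt N$ undetectable factors to imitate it.

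\medskip

Our main result is an estimator, computed from a short sequence of convex programs, such that
\[
|\widehat\theta-\theta|=O_P\!\left(\frac{1+r}{\sqrt N}\right).
\]
Here $r$ is an effective number of factors that never exceeds the actual number $R$. The bound is uniform over the model. It requires neither strong factors nor knowledge of $R$, and it does not require the interactions to be weak or the distribution of the network to be unimodal. We then prove that no estimator attains a rate faster than $\max\{1,R/\log^4N\}/\sqrt N$ when $R\le\sqrt N$. Thus, with $R\asymp N^a$ factors, transitivity can be estimated at a polynomial rate if and only if $a<1/2$.

\paragraph{Literature review:} The closest papers in econometrics either use several snapshots or restrict the heterogeneity. Graham (2016) and Dano, Graham and Sbai Sassi (2026) separate transitivity from unobserved homophily in networks observed repeatedly. With one snapshot, Pelican and Graham (2020) test for strategic interaction under degree heterogeneity and observed homophily. Gao, Li and Xu (2026) obtain identification in complete-information games with additive fixed effects, and give conditions for estimation in sparse networks. Additive effects do not generate latent homophily. Peixoto (2022) proposes a Bayesian method to separate community structure from triadic closure. To our knowledge, no earlier work gives a consistent estimator of transitivity from one dense network under an unknown factor structure.

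\medskip

Our model is an exponential random graph (Frank and Strauss, 1986), with the economic foundation of Mele (2017). The first-order equivalence with independent links is due to Bhamidi, Bresler and Sly (2011), Chatterjee and Diaconis (2013), and Eldan and Gross (2018). Several papers go beyond first order when agents are homogeneous. Bresler and Nagaraj (2018) test against Erd\H{o}s--R\'enyi graphs, Mukherjee and Xu (2023) estimate the two-star model, and Deb (2025) derives limit theory for the pseudolikelihood estimator of the edge coefficient. Mukherjee, Sen and Wu (2026) study joint pseudolikelihood estimation in the edge--triangle model, and show that it is asymptotically ill-conditioned in the ferromagnetic regime.

\medskip

We borrow several tools. Centered triangle counts were used by Bubeck, Ding, Eldan and R\'acz (2016) to detect latent geometry. Our first step is a nuclear norm regularized fit, as in Negahban and Wainwright (2011) and Zeleneev and Zhang (2025). Controlling the effect of weak factors through a nuclear norm bound follows Armstrong, Weidner and Zeleneev (2022), who study linear panels with exogenous regressors. Our residuals are related to the interaction screening of Vuffray, Misra, Lokhov and Chertkov (2016). The concentration argument builds on Chatterjee (2007), with an entropy step as in Mackey et al.\ (2014). The lower bound combines the Hubbard--Stratonovich transformation with moment matching in the style of Lepski, Nemirovski and Spokoiny (1999).

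\paragraph{Outline:} Section \ref{sec:model} describes the model and the estimators, and Section \ref{sec:example} explains the idea in a special case. Section \ref{sec:theory} states the theorems. Section \ref{sec:impl} covers computation. All proofs are in the Appendix.

\section{Model and Estimators}\label{sec:model}

\subsection{Model}

The data are a symmetric $N\times N$ matrix $Y$ with entries in $\{0,1\}$ and zero diagonal, and symmetric covariates $X_{ij}\in\mathbb R^{d_x}$. The surplus from a link between agents $i$ and $j$ is
\begin{equation}\label{eq:index}
z_{ij}=\mu_{ij}+\varphi D_{ij}+\theta S_{ij},\qquad \mu_{ij}=X_{ij}'\beta+\pi_{ij},\qquad \pi_{ij}=\alpha_i'\gamma_j,
\end{equation}
where $\pi$ is symmetric and, for $i\ne j$,
\[
D_{ij}=\frac1N\sum_{k\ne i,j}(Y_{ik}+Y_{jk}),\qquad S_{ij}=\frac1N\sum_{k}Y_{ik}Y_{kj}.
\]
The vectors $\alpha_i$ and $\gamma_j$ are unobserved effects of unknown dimension $R$. The popularity coefficient $\varphi$ is a nuisance parameter. With $\one$ the vector of ones, we write $S=Y^2/N$ and $D=(Y\one\one'+\one\one'Y-2Y)/N$, and use these formulas to fill in the diagonal of $z$.

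\medskip

In each period a randomly chosen pair meets. It forms or keeps the link if and only if $z_{ij}$ exceeds a new standard logistic shock. This Markov chain is reversible, with stationary distribution
\begin{equation}\label{eq:model}
\Pr(Y=y)\propto\exp\Big(\sum_{i<j}\mu_{ij}y_{ij}+\frac\varphi N\sum_i\sum_{j<k}y_{ij}y_{ik}+\frac\theta N\sum_{i<j<k}y_{ij}y_{jk}y_{ik}\Big).
\end{equation}
Equivalently, $\Pr(Y_{ij}=1\mid\text{all other links})=\Lambda(z_{ij})$, where $\Lambda$ is the logistic distribution function. When $\theta=\varphi=0$, this is the undirected version of the logit factor model of Chen, Fern\'andez-Val and Weidner (2021).

\medskip

For a matrix $A$, let $\sigma_1(A)\ge\sigma_2(A)\ge\dots$ be its singular values, and let $\|A\|$, $\|A\|_F$ and $\|A\|_*$ be its spectral, Frobenius and nuclear norms. We measure the size of the effects by the factorization norm, and their complexity by an effective number of factors:
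\[
\fn A:=\inf\Big\{\max_i\|a_i\|\max_j\|b_j\|:\ A_{ij}=a_i'b_j\Big\},\qquad r(A):=\sum_{k}\min\Big\{1,\frac{\sigma_k(A)}{\sqrt N}\Big\}.
\]
The infimum is over vectors of any dimension. A factor counts as one in $r(A)$ if it is above the noise level $\sqrt N$, and as a fraction otherwise. Three examples accompany the analysis.

\begin{example}[Finitely many factors]\label{ex:finite}
Let $\alpha_i,\gamma_j\in\mathbb R^R$ have bounded Euclidean norm, where $R$ may grow with $N$. Then $\fn\pi$ is bounded and $r(\pi)\le R$. For fixed $R$, a bound on $\fn\pi$ is equivalent to a bound on $\max_{i,j}|\pi_{ij}|$. This case includes degree heterogeneity, block models and homophily in squared latent distance.
\end{example}

\begin{example}[Infinitely many factors]\label{ex:hilbert}
Let $(\alpha_i,\gamma_i)$ be i.i.d.\ draws from any fixed distribution of bounded elements of $\ell^2$. This case includes the distance model $\pi_{ij}=-\|\xi_i-\xi_j\|$ of Hoff, Raftery and Handcock (2002) with bounded positions, because Euclidean distance is a squared Hilbert space distance (Schoenberg, 1938).
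\end{example}

\begin{example}[Nonparametric heterogeneity]\label{ex:holder}
Let $\pi_{ij}=g(\xi_i,\xi_j)$ for arbitrary points $\xi_i\in[0,1]^d$. The function $g$ is unknown and symmetric, and the sections $g(x,\cdot)$ lie in a fixed H\"older ball of order $s>d/2$.
\end{example}

\subsection{Average Partial Effects}

The average effect of common friends on the link probability, holding the other determinants of the surplus fixed, is
\[
\delta:=\frac{\theta}{N(N-1)}\sum_{i\ne j}\Lambda'(z_{ij}).
\]
We estimate it by plugging in the estimators of $\theta$ and $z$ defined next.

\subsection{Estimators}

Let $\circ$ be the entrywise product. The functions $\exp$ and $\Lambda$ act on matrices entry by entry, whereas powers are matrix powers. Define
\[
\bar Y:=\one\one'-\mathbb I-Y,\qquad T:=\frac{\tr Y^3}{N},\qquad \mathcal L(\zeta):=\sum_{i\ne j}\big[\log(1+e^{\zeta_{ij}})-Y_{ij}\zeta_{ij}\big].
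\]
The estimator uses a bound $B\ge1$ on the parameters and a level $\lambda=\kappa\sqrt N$, where $\kappa$ is a constant. It iterates the following map, which takes a trial value $t\in[-B,B]$ and a symmetric offset $O$.

\begin{algorithm}[One step]\label{alg:step}
(i) Fit the heterogeneity: set $\widehat z=tS+O+\widehat\Gamma$, where
\[
\widehat\Gamma\in\argmin_{\Gamma=\Gamma',\ \fn\Gamma\le10B}\ \mathcal L(tS+O+\Gamma)+\lambda\|\Gamma\|_*.
\]
(ii) Form the residual matrix $M=Y-\bar Y\circ e^{\widehat z}$. Let $\widetilde M$ be $M$ with its eigenvalues clipped to $[-2\lambda,2\lambda]$. (iii) Return $\widehat z$ and
\[
t^+:=3t+\frac{\tr\widetilde M^3}{T},
\]
clipped to $[-B,B]$. If $T=0$, set $t^+=t$.
\end{algorithm}

The \emph{basic estimator} $(\widehat\theta,\widehat z)$ starts at $t=0$ and applies Algorithm \ref{alg:step} $\lceil\log_2N\rceil$ times with $O=0$, replacing $t$ by $t^+$ each time. It treats $X_{ij}'\beta$ as part of the heterogeneity.

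\medskip

The \emph{joint estimator} $(\widehat\theta,\widehat\beta,\widehat z)$ uses the covariates, a compact set $\mathcal B$ containing $\beta$, and an upper bound $\bar R$ on $R$. Let $b\cdot X$ be the matrix with entries $X_{ij}'b$. Start at $t=0$ and any $b\in\mathcal B$. In each of $\lceil\log_2N\rceil$ rounds, apply Algorithm \ref{alg:step} with $O=b\cdot X$, and replace $(t,b)$ by $(t^+,b^+)$, where
\begin{equation}\label{eq:bstep}
b^+\in\argmin_{b\in\mathcal B}\sum_{k>\bar R+2}\sigma_k^2\big(\widehat z-t^+S-b\cdot X\big).
\end{equation}

\section{A Simple Motivating Example}\label{sec:example}

Let $W:=Y-\frac12(\one\one'-\mathbb I)$, so that $W_{ij}=\pm\frac12$ for $i\ne j$. Take $\varphi=-\theta/2$ and $\mu=\frac{\theta(N-2)}{4N}\one\one'+\Gamma$ for a symmetric matrix $\Gamma$. Then $z_{ij}=\Gamma_{ij}+\theta(W^2)_{ij}/N$ for $i\ne j$, and \eqref{eq:model} becomes
\begin{equation}\label{eq:centered}
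\Pr(Y=y)\propto\exp\Big(\tfrac12\tr(\Gamma W)+\frac{\theta}{6N}\tr W^3\Big).
\end{equation}
The rest of this section is heuristic, and the proofs do not rely on it.

\medskip

Suppose first that $\Gamma=0$ and $\theta$ is small. Up to additive effects, the common friends variable equals $(W^2)_{ij}/N$, whose variance is about $1/(16N)$. The regressor of interest is therefore asymptotically collinear with the fixed effects. The remaining variation is still informative. Given the other links, $W_{ij}$ has mean close to $\theta(W^2)_{ij}/(4N)$, so
\[
\E\tr W^3=\sum_{i\ne j}\E\big[W_{ij}(W^2)_{ij}\big]\approx\frac{\theta N^2}{64}.
\]
The standard deviation of $\tr W^3$ is of order $N^{3/2}$. This points to an error of order $N^{-1/2}$ for $\theta$.

\medskip

Now let $\Gamma$ have an eigenvalue $\sigma$. It adds about $(\sigma/4)^3$ to $\tr W^3$, so one strong factor, with $\sigma$ of order $N$, overwhelms the signal. However, a factor with $|\sigma|\gg\sqrt N$ is visible in the data and can be removed. What remains of it, like any factor too weak to be seen, contributes at most a multiple of $N^{3/2}$. With $R$ factors we expect an error of order $R/\sqrt N$.

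\medskip

Algorithm \ref{alg:step} carries this calculation over to general link probabilities. We show that its residuals satisfy $\tr\widetilde M^3\approx(\theta-3t)T$. The constant of proportionality is the observed triangle count, which is the reason for using these residuals in place of $Y-\Lambda(\widehat z)$.

\section{Asymptotic Theory}\label{sec:theory}

All statements are conditional on the covariates and the unobserved effects.

\subsection{Transitivity parameter}

\begin{assumption}[Strategic factor model]\label{ass:1}
(i) Model: $Y$ has distribution \eqref{eq:model}. (ii) Bounds: $|\theta|\le B$, $|\varphi|\le B$ and $\fn\mu\le B$.
\end{assumption}

The constant $B$ can be arbitrarily large. Part (ii) keeps the link probabilities away from zero and one, so the network is dense. It accommodates the usual measures of observed homophily: indicators of a shared group have factorization norm one, and distances between bounded locations have bounded factorization norm.

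\begin{theorem}[Rate of convergence of $\widehat\theta$]\label{th:main}
There is a constant $\kappa_0$, depending only on $B$, with the following property. For every $\kappa\ge\kappa_0$ and $\eta\in(0,1)$ there is $C=C(B,\kappa,\eta)$ such that, for all $N\ge3$ and every model satisfying Assumption \ref{ass:1}, the basic estimator obeys
\[
|\widehat\theta-\theta|+|\widehat\delta-\delta|\le C\,\frac{1+r(\mu)}{\sqrt N},\qquad \frac{\|\widehat z-z\|_F^2}{N^2}\le C\,\frac{1+r(\mu)}{N},
\]
with probability at least $1-\eta$.
\end{theorem}

The estimator adapts to $r(\mu)$, which it does not use. We now evaluate the bound in the examples, taking $\mu=\pi$ and $B$ large enough.

\medskip
\noindent\textbf{Example \ref{ex:finite}} (Finitely many factors). \textit{The error is $O_P(R/\sqrt N)$, uniformly over the strength of the factors. The estimator is consistent whenever $R=o(\sqrt N)$.}

\medskip
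\noindent\textbf{Example \ref{ex:hilbert}} (Infinitely many factors). \textit{Let $\alpha_i^{K}$ and $\gamma_i^{K}$ omit the first $K$ coordinates. Then}
\begin{equation}\label{eq:tail}
\frac1N\sum_{k>K}\sigma_k(\pi)\le\Big(\frac1N\sum_i\|\alpha_i^K\|^2\Big)^{1/2}\Big(\frac1N\sum_i\|\gamma_i^K\|^2\Big)^{1/2}.
\end{equation}
\textit{By the law of large numbers and dominated convergence, the right side tends to zero almost surely when $N\to\infty$ and then $K\to\infty$. Hence $r(\pi)=o(\sqrt N)$, and $\widehat\theta$ is consistent.}

\medskip
\noindent\textbf{Example \ref{ex:holder}} (Nonparametric heterogeneity). \textit{Approximate $g(x,\cdot)$ by Taylor polynomials on dyadic cubes of side $2^{-m}$. This gives matrices $\pi_m$ with rank $O(2^{md})$ and entrywise error $O(2^{-ms})$. By \eqref{eq:n1} in the Appendix, $\fn{\pi_{m+1}-\pi_m}=O(2^{-m(s-d/2)})$. Summing over $m$ shows that $\fn\pi$ is bounded and that $r(\pi)=O(2^{md}+\sqrt N\,2^{-m(s-d/2)})$. The best choice of $m$ yields}
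\[
\widehat\theta-\theta=O_P\big(N^{-(2s-d)/(4s+2d)}\big).
\]

\subsection{Covariate coefficients}

Covariates such as distance have a growing effective number of factors. The joint estimator avoids paying for it.

\begin{assumption}[Covariates]\label{ass:2}
(i) Parameters: $\rank(\pi)\le\bar R$ for a fixed $\bar R$, $\beta\in\mathcal B$, and $\fn{b\cdot X}\le B$ for all $b\in\mathcal B$. (ii) Non-collinearity: for some $c_X>0$, all large $N$ and all $b\in\mathbb R^{d_x}$,
$\sum_{k>2\bar R+4}\sigma_k^2(b\cdot X)\ge c_X\|b\|^2N^2$.
(iii) Spectral tails: for each $b\in\mathbb R^{d_x}$, $\lim_{K\to\infty}\limsup_{N\to\infty}N^{-1}\sum_{k>K}\sigma_k(b\cdot X)=0$.
\end{assumption}

Part (ii) is a version of the usual generalized non-collinearity condition. We impose it on the exogenous covariates only, and not on $S$. By \eqref{eq:tail}, part (iii) holds for distances and group indicators built from bounded i.i.d.\ attributes.

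\begin{theorem}[Rate of convergence of the joint estimator]\label{th:joint}
Under Assumptions \ref{ass:1} and \ref{ass:2}, and for any fixed $\kappa\ge\kappa_0$, the joint estimator satisfies
\[
|\widehat\theta-\theta|+\|\widehat\beta-\beta\|+|\widehat\delta-\delta|=O_P(N^{-1/2}).
\]
\end{theorem}

\subsection{Optimality and Inference}

Let $\mathcal P_{N,R}$ be the set of models without covariates that satisfy Assumption \ref{ass:1} and have $\rank(\mu)\le R$.

\begin{theorem}[Lower bound]\label{th:lower}
There is an absolute constant $c>0$ with the following property. Let $1\le R\le\sqrt N$ and
\[
a_N:=\frac{c}{\sqrt N}\max\Big\{1,\frac{R}{\log^4N}\Big\}.
\]
For all large $N$ there are two mixtures $Q_0$ and $Q_1$ of models in $\mathcal P_{N,R}$ whose total variation distance is at most $1/3$. All components of $Q_0$ have $\theta=\varphi=0$, and all components of $Q_1$ have $\theta=\theta_1$ for some $\theta_1\ge2a_N$. Consequently,
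\[
\inf_{\widetilde\theta}\sup_{\mathcal P_{N,R}}\Pr\big(|\widetilde\theta-\theta|\ge a_N\big)\ge\tfrac13,
\]
where the infimum is over all estimators.
\end{theorem}

Theorems \ref{th:main} and \ref{th:lower} show that the minimax rate is exactly $N^{-1/2}$ for fixed $R$. For $R\le\sqrt N$ it is $R/\sqrt N$ up to a factor $\log^4N$. The classes $\mathcal P_{N,R}$ increase with $R$, so for $R\ge\sqrt N$ no estimator converges uniformly at a rate faster than $1/\log^4N$.

\begin{remark}[Confidence intervals]
By Theorem \ref{th:main}, the interval $\widehat\theta\pm C(1+R)/\sqrt N$ has coverage at least $1-\eta$ on $\mathcal P_{N,R}$. Checking whether it contains zero gives a test of no transitivity that is robust to latent homophily. Conversely, any interval with uniform coverage $3/4$ contains both $0$ and $\theta_1$ with $Q_0$-probability at least $1/6$. The length of our interval therefore has the optimal order, up to the same logarithmic factor.
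\end{remark}

\begin{remark}[Scope]
We do not derive a limiting distribution, and the constant $C$ is not optimized, so the interval is conservative. We make no optimality claim for $\widehat\beta$. We also leave open the exact power of the logarithm, and whether uniform consistency is possible when $R\ge\sqrt N$.
\end{remark}

\section{Implementation Details}\label{sec:impl}

Step (i) of Algorithm \ref{alg:step} is a convex program. The constraint $\fn\Gamma\le10B$ says that $\Gamma$ is the off-diagonal block of a positive semidefinite $2N\times2N$ matrix with diagonal entries at most $10B$. Steps (ii) and (iii) need one eigendecomposition. The basic estimator thus solves $\lceil\log_2N\rceil$ convex programs, and never evaluates the normalizing constant of \eqref{eq:model} or simulates a network. The joint estimator adds the $d_x$-dimensional problem \eqref{eq:bstep}, which is least squares with interactive effects applied to the fitted index. The role of $\lambda$ is to exceed the spectral norm of the noise. We have not studied data-driven choices of $\kappa$ or finite-sample performance.

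\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
Armstrong, T., M. Weidner and A. Zeleneev (2022). Robust estimation and inference in panels with interactive fixed effects. arXiv:2210.06639.

Bhamidi, S., G. Bresler and A. Sly (2011). Mixing time of exponential random graphs. \emph{Annals of Applied Probability} 21.

Bresler, G. and D. Nagaraj (2018). Optimal single sample tests for structured versus unstructured network data. \emph{Conference on Learning Theory}.

Bubeck, S., J. Ding, R. Eldan and M. R\'acz (2016). Testing for high-dimensional geometry in random graphs. \emph{Random Structures and Algorithms} 49.

Chatterjee, S. (2007). Stein's method for concentration inequalities. \emph{Probability Theory and Related Fields} 138.

Chatterjee, S. and P. Diaconis (2013). Estimating and understanding exponential random graph models. \emph{Annals of Statistics} 41.

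Chen, M., I. Fern\'andez-Val and M. Weidner (2021). Nonlinear factor models for network and panel data. \emph{Journal of Econometrics} 220.

Dano, K., B. Graham and Y. Sbai Sassi (2026). Homophily and transitivity in dynamic network formation. arXiv:2609.14049.

Deb, N. (2025). Pivotal CLTs for pseudolikelihood via conditional centering in dependent random fields. arXiv:2510.04972.

Eldan, R. and R. Gross (2018). Exponential random graphs behave like mixtures of stochastic block models. \emph{Annals of Applied Probability} 28.

Frank, O. and D. Strauss (1986). Markov graphs. \emph{Journal of the American Statistical Association} 81.

Gao, W., M. Li and Z. Xu (2026). Tractable identification of strategic network formation models with unobserved heterogeneity. arXiv:2603.08634.

Graham, B. (2016). Homophily and transitivity in dynamic network formation. NBER Working Paper 22186.

Hoff, P., A. Raftery and M. Handcock (2002). Latent space approaches to social network analysis. \emph{Journal of the American Statistical Association} 97.

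Lee, T., A. Shraibman and R. \v{S}palek (2008). A direct product theorem for discrepancy. \emph{IEEE Conference on Computational Complexity}.

Lepski, O., A. Nemirovski and V. Spokoiny (1999). On estimation of the $L_r$ norm of a regression function. \emph{Probability Theory and Related Fields} 113.

Linial, N., S. Mendelson, G. Schechtman and A. Shraibman (2007). Complexity measures of sign matrices. \emph{Combinatorica} 27.

Mackey, L., M. Jordan, R. Chen, B. Farrell and J. Tropp (2014). Matrix concentration inequalities via the method of exchangeable pairs. \emph{Annals of Probability} 42.

Mele, A. (2017). A structural model of dense network formation. \emph{Econometrica} 85.

Mukherjee, S., A. Sen and Q. Wu (2026). Joint parameters estimation in cubic tensor model. arXiv:2607.29619.

Mukherjee, S. and Y. Xu (2023). Statistics of the two star ERGM. \emph{Bernoulli} 29.

Negahban, S. and M. Wainwright (2011). Estimation of (near) low-rank matrices with noise and high-dimensional scaling. \emph{Annals of Statistics} 39.

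Peixoto, T. (2022). Disentangling homophily, community structure, and triadic closure in networks. \emph{Physical Review X} 12.

Pelican, A. and B. Graham (2020). An optimal test for strategic interaction in social and economic network formation between heterogeneous agents. arXiv:2009.00212.

Schoenberg, I. (1938). Metric spaces and positive definite functions. \emph{Transactions of the American Mathematical Society} 44.

Vuffray, M., S. Misra, A. Lokhov and M. Chertkov (2016). Interaction screening: Efficient and sample-optimal learning of Ising models. arXiv:1605.07252.

Zeleneev, A. and W. Zhang (2025). Tractable estimation of nonlinear panels with interactive fixed effects. arXiv:2511.15427.
\par}

\appendix
\section{Proofs}

\subsection{Notation and Norms}

Assumption \ref{ass:1} is in force throughout. Positive constants $c$ and $C$ may change from line to line and, unless stated otherwise, depend only on $B$. We write $\langle A_1,A_2\rangle=\tr(A_1'A_2)$, and $A_{\rm off}$ for $A$ with its diagonal set to zero.

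The norm $\fn\cdot$ is known as $\gamma_2$. We use the following standard properties (Linial et al., 2007; Lee, Shraibman and \v{S}palek, 2008):
\begin{gather}
\max_{i,j}|A_{ij}|\le\fn A\le\sqrt{\rank A}\,\max_{i,j}|A_{ij}|,\qquad \|A\|_*\le N\fn A,\label{eq:n1}\\
\|A_1\circ A_2\|_\#\le\fn{A_1}\|A_2\|_\#\quad\text{for the spectral, nuclear and factorization norms.}\label{eq:n2}
\end{gather}
In particular, a power series $\sum_kg_kx^k$ applied entrywise to $A$ has factorization norm at most $\sum_k|g_k|\fn A^k$. Also,
\[
r(A)=\min_{A_1}\big\{\rank(A_1)+\|A-A_1\|_*/\sqrt N\big\},
\]
so $r$ is subadditive. Since $\fn S\le1$ and $\fn D\le4$, we have $\fn z\le6B$ and $\fn{e^z}\le C$.

Define the symmetric matrices
\begin{gather*}
P:=\Lambda(z)_{\rm off},\qquad E:=Y-P,\qquad A:=\bar Y\circ e^z,\qquad U:=Y-A,\\
H:=\bar Y\circ U^2,\qquad Z:=E^2/N.
\end{gather*}
Checking the cases $Y_{ij}=0$ and $Y_{ij}=1$ gives
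\begin{equation}\label{eq:ident}
U=E+e^z\circ E,\qquad U\circ E=Y-e^z\circ E.
\end{equation}
Hence $\|U\|\le C\|E\|$. For a pair $e=\{i,j\}$, both $E_e$ and $U_e$ have mean zero given all other links. We use the following property repeatedly.
\begin{itemize}
\item[(L)] Changing $Y_e$ leaves $z_e$ unchanged. For another pair $e'$, it changes $z_{e'}$ by at most $2B/N$ if $e'$ shares an agent with $e$, and not at all otherwise.
\end{itemize}

\subsection{Spectral Bounds}

\begin{lemma}\label{lem:spec}
We have $\E\exp(c\|E\|^2)\le e^{CN}$. With probability at least $1-2e^{-N}$, $\|E\|\le C\sqrt N$ and $\|H\|\le CN$.
\end{lemma}

\begin{proof}[\bf Proof]
\# \underline{A differential inequality.} For a function $g$ of the network, let $g^1$ and $g^0$ be its values with $Y_e$ set to one and zero, and let $\partial_eg=g^1-g^0$. With $v_e=P_e(1-P_e)$, conditioning on the other links gives $\E[E_eg]=\E[v_e\partial_eg]$.

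Let $f=\sum_eb_ew_eE_e$, where the $b_e$ are functions of the network and $w_e$ is $1$ or $1+e^{z_e}$. The weight $w_e$ is bounded and does not depend on $Y_e$. Put $\bar b_e=\max(|b_e^0|,|b_e^1|)$. For $u\ge0$,
\[
|\partial_e(b_ee^{uf})|\le\big(|\partial_eb_e|+u\bar b_e|\partial_ef|\big)\big(e^{uf^0}+e^{uf^1}\big).
\]
The first factor does not depend on $Y_e$. Moreover, $v_e(e^{uf^0}+e^{uf^1})$ is at most the conditional mean of $e^{uf}$ given the other links. Let $k(u)=\log\E e^{uf}$, and let $\E_u$ be expectation under the law tilted by $e^{uf}$. Then
\begin{equation}\label{eq:stein}
|k'(u)|=|\E_uf|\le C\,\E_u\sum_e\big(|\partial_eb_e|+u\bar b_e|\partial_ef|\big).
\end{equation}

\# \underline{Bound for $E$.} Take constants $b_e$ and $w_e=1$. By (L), $|\partial_ef|\le|b_e|+(C/N)\sum_{e'}|b_{e'}|$, where the sum is over the $2(N-2)$ pairs that share one agent with $e$. Thus $\sum_e|b_e||\partial_ef|\le C\sum_eb_e^2$, and \eqref{eq:stein} gives $k(u)\le Cu^2\sum_eb_e^2$. Apply this to $f=\pm x'Ex$, for $x$ in a $1/4$-net of the unit sphere with at most $9^N$ points. We obtain $\Pr(\|E\|>s)\le2\cdot9^Ne^{-cs^2}$, which implies both claims about $E$.

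\# \underline{Bound for $H$.} Fix unit vectors $x,y$ and a partition of the agents into sets $\mathcal I,\mathcal J,\mathcal K$. Let $V$ be the $\mathcal I\times\mathcal J$ matrix with entries $x_iy_j\bar Y_{ij}$, so that $\|V\|_F\le1$. Consider
\[
f=\sum_{i\in\mathcal I,\,j\in\mathcal J,\,k\in\mathcal K}V_{ij}U_{ik}U_{jk}=\langle U_{\mathcal{IK}},b\rangle,\qquad b:=VU_{\mathcal{JK}},\qquad b^*:=V'U_{\mathcal{IK}}.
\]
This has the form above, with $e$ ranging over $\mathcal I\times\mathcal K$. Both $\|b\|_F$ and $\|b^*\|_F$ are at most $\|U\|$.

Change the link $e=\{i,k\}$. The matrix $V$ is unaffected. By (L), $U_{\mathcal{IK}}$ changes by $O(1)$ in entry $(i,k)$, by $O(1/N)$ in the rest of row $i$ and column $k$, and nowhere else. The matrix $U_{\mathcal{JK}}$ changes only in column $k$, by $O(1/N)$ per entry. Hence $|\partial_eb_e|\le C|x_i|/\sqrt N$, so that $\sum_e|\partial_eb_e|\le CN$ and $\sum_e|\partial_eb_e|^2\le C$. Since $f$ is bilinear in the two blocks of $U$,
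\[
|\partial_ef|\le C|b_{ik}|+\frac CN\Big(\sum_{k'}|b_{ik'}|+\sum_{i'}|b_{i'k}|+\sum_j|b^*_{jk}|\Big)+\frac C{\sqrt N}.
\]
The last term bounds the product of the two changes. By Cauchy--Schwarz, $\sum_e(\partial_ef)^2\le C(\|U\|^2+N)$. The same bound holds for $\sum_e\bar b_e^2$. Therefore \eqref{eq:stein} gives
\[
|k'(u)|\le CN+Cu\,\E_u\|E\|^2\qquad(0\le u\le1).
\]
The tilted law has relative entropy $uk'(u)-k(u)$, and $k(u)\ge uk'(0)\ge-CN$. By the Donsker--Varadhan inequality and the first part,
\[
c\,\E_u\|E\|^2\le uk'(u)-k(u)+\log\E e^{c\|E\|^2}\le uk'(u)+CN.
\]
Thus $|k'(u)|\le CN+Cu^2|k'(u)|$. For a small constant $u_0>0$, it follows that $k(u_0)\le CN$.

Finally, assign each agent independently and uniformly to one of the three sets. The average of $f$ over assignments is $x'Hy/27$. Jensen's inequality gives $\E\exp(u_0x'Hy/27)\le e^{CN}$. A union bound over $x$ and $y$ in the net completes the proof.
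\end{proof}

\subsection{Sums over Cycles}

\begin{lemma}\label{lem:local}
Let $F$ be a set of at most eight agents. Let $g$ be a product of at most ten factors of the form $E_e$, $U_e$ or $A_e$, for pairs $e\subset F$. Call a pair \emph{free} if it occurs in exactly one factor, and that factor is $E_e$ or $U_e$. If there are $q$ free pairs, then $|\E g|\le CN^{-\lceil q/3\rceil}$.
\end{lemma}

\begin{proof}[\bf Proof]
Condition on all links that are not inside $F$. The links inside $F$ then have law proportional to
\begin{equation}\label{eq:locallaw}
\exp\Big(\sum_{e\subset F}z_e^Fy_e+\sum_\omega s_\omega\prod_{e\in\omega}y_e\Big),\qquad\text{and}\qquad z_e=z_e^F+\sum_{\omega\ni e}s_\omega\prod_{e'\in\omega\setminus\{e\}}y_{e'}.
\end{equation}
Here the $z_e^F$ are bounded and depend only on the conditioning links. The index $\omega$ ranges over the two-stars and triangles in $F$, viewed as sets of two or three pairs, with $s_\omega=\varphi/N$ and $s_\omega=\theta/N$ respectively.

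Regard the $s_\omega$ as separate variables in both formulas. The conditional mean of $g$ is then a smooth function $\Psi(s)$, with uniformly bounded derivatives of each fixed order. Suppose that $s_\omega=0$ for every $\omega$ containing some free pair $e$. Then $Y_e$ is independent of the other links and has mean $\Lambda(z_e)$, and no other factor depends on it. Hence $\Psi(s)=0$.

A monomial of degree less than $\lceil q/3\rceil$ involves sets $\omega$ that together miss some free pair. Its coefficient in the Taylor expansion of $\Psi$ at zero therefore vanishes. The result follows because $|s_\omega|\le B/N$.
\end{proof}

\begin{lemma}\label{lem:cycles}
For $\eta\in(0,1)$ and $N\ge N_0(B,\eta)$, there is an event $\mathcal G$ of probability at least $1-\eta$ on which the bounds of Lemma \ref{lem:spec} hold, $T\ge cN^2$, and
\[
|\tr U^3+2\theta T|\le C_\eta N^{3/2},\qquad |\langle H,e^z\circ Z\rangle-T|\le C_\eta N^{3/2},\qquad \|H\circ Z\|_F\le C_\eta N.
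\]
The constant $C_\eta$ depends only on $B$ and $\eta$.
\end{lemma}

\begin{proof}[\bf Proof]
The matrices $P$, $A$ and $U\circ E$ have bounded entries. By \eqref{eq:ident} and \eqref{eq:n2}, each differs from $Y$ by $O(\sqrt N)$ in spectral norm on the event of Lemma \ref{lem:spec}. Since $|\tr(A_1A_2A_3)|\le\|A_1\|\|A_2\|_F\|A_3\|_F$, on that event
\begin{equation}\label{eq:replace}
\tr(A_1A_2A_3)=NT+O(N^{5/2})\qquad\text{for all }A_1,A_2,A_3\in\{Y,P,A,U\circ E\}.
\end{equation}
Because $P_{ij}\ge c$ for $i\ne j$, this gives $T\ge cN^2$. We intersect that event with three others obtained below from Markov's inequality.

\# \underline{Triangles.} For a set $F$ of three agents, let $h_F$ be the sum over $\omega$ in the exponent of \eqref{eq:locallaw}, and define
\[
\psi_F:=e^{-h_F}\prod_{e\subset F}\big[Y_e-(1-Y_e)e^{z_e^F}\big].
\]
Fix $e\subset F$. Given all other links, the law of $Y_e$ is proportional to $\exp(z_e^FY_e+h_F)$. The two other brackets do not depend on $Y_e$. The conditional mean of $\psi_F$ is therefore proportional to $e^{z_e^F}-e^{z_e^F}=0$.

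Now take another triple $F'$. The variable $\psi_{F'}$ depends only on links that involve an agent of $F'$. If $|F\cap F'|\le1$, some pair in $F$ is disjoint from $F'$, so $\E\psi_F\psi_{F'}=0$. If $|F\cap F'|=2$, choose $e\subset F$ with $e\not\subset F'$. Changing $Y_e$ changes $\psi_{F'}$ by $O(1/N)$, so $|\E\psi_F\psi_{F'}|\le C/N$. There are $O(N^4)$ such pairs of triples. Hence
\begin{equation}\label{eq:psi}
\E\Big(\sum_F\psi_F\Big)^2\le CN^3.
\end{equation}

If $F$ contains $m$ links, \eqref{eq:locallaw} shows that $\psi_F=e^{-\nu_m/N}\prod_{e\subset F}U_e$, where
\[
\nu_0=0,\qquad\nu_1=2\varphi,\qquad\nu_2=\nu_3=\theta+3\varphi.
\]
The sums of $U_{ij}U_{jk}U_{ki}$ over ordered triples with three, two and one links are $\tr Y^3$, $-3\tr(AY^2)$ and $3\tr(A^2Y)$. Expanding the exponential and using \eqref{eq:replace},
\[
6\sum_F\psi_F=\tr U^3-(\nu_3-3\nu_2+3\nu_1)T+O(N^{3/2})=\tr U^3+2\theta T+O(N^{3/2}).
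\]
The popularity coefficient cancels. Together with \eqref{eq:psi}, this proves the first bound.

\# \underline{Four-cycles.} Separating equal from distinct intermediate agents,
\[
N\langle H,e^z\circ Z\rangle=\tr\big(A(U\circ E)^2\big)+\Sigma,\qquad \Sigma:=\sum_{i,j,k,l\text{ distinct}}A_{ij}U_{ik}U_{kj}E_{il}E_{lj}.
\]
The trace is $NT+O(N^{5/2})$ by \eqref{eq:replace}. Expand $\E\Sigma^2$ and group the terms by the number $m$ of distinct agents. Each group has $O(N^m)$ terms. If $m\ge7$, the two quadruples share at most one agent. There are then eight free pairs, and each term is $O(N^{-3})$ by Lemma \ref{lem:local}. If $m=6$, some agent belongs to only one quadruple. There is then a free pair, and each term is $O(N^{-1})$. If $m\le5$, each term is $O(1)$. Thus $\E\Sigma^2\le CN^5$, which proves the second bound.

\# \underline{Fourth moments.} For $i\ne j$, expand $\E[((U^2)_{ij})^4]$ as a sum over four intermediate agents. With four distinct agents there are eight free pairs, and with three there are four. By Lemma \ref{lem:local}, the sum is at most $C(N^{4-3}+N^{3-2}+N^2)\le CN^2$. The same holds for $E^2$. By Cauchy--Schwarz, $\E[H_{ij}^2Z_{ij}^2]\le C$. Since $H$ has zero diagonal, this proves the third bound.
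\end{proof}

\subsection{Expansion of One Step}

The next lemma is deterministic given $\mathcal G$. It therefore applies to values of $t$ and $O$ that depend on the data.

\begin{lemma}\label{lem:step}
There is $\kappa_0=\kappa_0(B)$ such that the following holds on $\mathcal G$ for $\kappa\ge\kappa_0$. For every $\varepsilon>0$, every $t\in[-B,B]$ and every symmetric $O$ with $\fn O\le B$, the output of Algorithm \ref{alg:step} satisfies
\[
\|\widehat z-z\|_F^2\le CN\rho,\qquad|t^+-\theta|\le\frac{C\rho}{\sqrt N},\qquad\rho:=K_\varepsilon+r(\mu-O)+\varepsilon\sqrt N\,|t-\theta|.
\]
Here $K_\varepsilon\ge1$ depends only on $(B,\varepsilon)$. The constant $C$ depends on $(B,\kappa,\eta)$, but not on $\varepsilon$.
\end{lemma}

\begin{proof}[\bf Proof]
Let $h=\theta-t$ and
\[
\Gamma^*:=\mu-O+\varphi D+h(S-Z),\qquad\text{so that}\qquad tS+O+\Gamma^*=z-hZ.
\]
Since $\fn Z\le1$ and $|h|\le2B$, we have $\fn{\Gamma^*}\le10B$. On $\mathcal G$, $\|Z\|_F\le\sqrt N\|E\|^2/N\le C\sqrt N$.

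\# \underline{Complexity of $\Gamma^*$.} Choose a polynomial $p$ within $\varepsilon/2$ of $\Lambda$ on $[-6B,6B]$, and apply it entrywise to $z$. By \eqref{eq:n1} and \eqref{eq:n2}, $\|p(z)\|_*\le C_\varepsilon N$. Its best rank-$K$ approximation has Frobenius error at most $C_\varepsilon N/\sqrt K$. Hence there is a matrix $P_1$, of rank at most $K=K(B,\varepsilon)$, with $\|P-P_1\|_F\le\varepsilon N+\sqrt N$. The last term accounts for the diagonal.

Now $S-Z=(PY+EP)/N$, and $\|Y\|_F,\|E\|_F\le N$. So $S-Z$ is the sum of a matrix of rank at most $2K$ and a matrix of nuclear norm at most $2\|P-P_1\|_F$. Also $r(\varphi D)\le2+2B$, because $\|Y\|_*\le N^{3/2}$. By subadditivity, $1+r(\Gamma^*)\le2\rho$ for a suitable $K_\varepsilon$.

\# \underline{Error of the fit.} The gradient of $\mathcal L$ at $z-hZ$ is $-E+[\Lambda(z-hZ)-\Lambda(z)]_{\rm off}$. Its spectral norm is at most $\|E\|+|h|\|Z\|_F\le C\sqrt N$, where $C$ depends only on $B$. Choose $\kappa_0$ so that this is at most $\lambda/2$, and so that $\|U\|\le\lambda$.

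Let $L=\widehat\Gamma-\Gamma^*$. All indices are bounded, so $\mathcal L$ is strongly convex in the off-diagonal entries. Optimality of $\widehat\Gamma$ gives
\[
c\|L_{\rm off}\|_F^2\le\tfrac\lambda2\|L\|_*+\lambda\big(\|\Gamma^*\|_*-\|\widehat\Gamma\|_*\big).
\]
Write $\Gamma^*=\Gamma_1+\Gamma_2$, where $\Gamma_1$ keeps the eigenvalues that exceed $\sqrt N$ in absolute value. Then $\rank\Gamma_1\le2\rho$ and $\|\Gamma_2\|_*\le2\sqrt N\rho$. Let $\Pi$ project on the kernel of $\Gamma_1$, and put $L_2=\Pi L\Pi$ and $L_1=L-L_2$. We have $\|\Gamma_1+L_2\|_*=\|\Gamma_1\|_*+\|L_2\|_*$ and $\|L_1\|_*\le2\sqrt\rho\,\|L\|_F$. Therefore
\[
c\|L_{\rm off}\|_F^2+\tfrac\lambda2\|L_2\|_*\le\tfrac{3\lambda}2\|L_1\|_*+2\lambda\|\Gamma_2\|_*\le C\sqrt{N\rho}\,\|L\|_F+CN\rho.
\]
The diagonal contributes at most $CN$ to $\|L\|_F^2$. With $\Delta:=\widehat z-z=L-hZ$, we conclude that
\begin{equation}\label{eq:fit}
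\|L\|_*\le C\sqrt N\rho,\qquad\|\Delta\|_F^2\le CN\rho.
\end{equation}

\# \underline{Clipping.} Let $G:=U-M=\bar Y\circ(e^{\widehat z}-e^z)$, so that $\|G\|_F^2\le CN\rho$. The matrix $\widetilde M$ is the Frobenius projection of $M$ on the spectral ball of radius $2\lambda$, and this ball contains $U$. Hence $\widetilde G:=U-\widetilde M$ satisfies $\|\widetilde G\|_F\le\|G\|_F$ and $\|\widetilde G\|\le3\lambda$. Expanding the cube,
\[
\big|\tr\widetilde M^3-\tr U^3+3\langle U^2,\widetilde G\rangle\big|\le6\lambda\|G\|_F^2.
\]
By Weyl's inequality, $\sigma_k(M)\le\sigma_k(G)+\lambda$. Thus
\[
\|\widetilde G-G\|_*=\sum_k(\sigma_k(M)-2\lambda)_+\le\sum_k(\sigma_k(G)-\lambda)_+\le\frac{\|G\|_F^2}{4\lambda}.
\]
Since $\|U^2\|\le\lambda^2$, we obtain
\begin{equation}\label{eq:cube}
\tr\widetilde M^3=\tr U^3-3\langle U^2,G\rangle+O(N^{3/2}\rho).
\end{equation}

\# \underline{The linear term.} Write $e^{\widehat z}-e^z=\Omega\circ\Delta$, where $\Omega=\int_0^1e^{z+u\Delta}\,du$. Then $\fn\Omega\le C$ and $|\Omega_{ij}-e^{z_{ij}}|\le C|\Delta_{ij}|$. We have the exact decomposition
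\[
\langle U^2,G\rangle=\langle H,\Omega\circ L\rangle-h\langle H,e^z\circ Z\rangle-h\langle H\circ Z,\Omega-e^z\rangle.
\]
By \eqref{eq:n2} and \eqref{eq:fit}, the first term is at most $\|H\|\fn\Omega\|L\|_*\le CN^{3/2}\rho$ in absolute value. By Lemma \ref{lem:cycles}, the second is $-hT+O(N^{3/2})$, and the third is at most $C\|H\circ Z\|_F\|\Delta\|_F\le CN^{3/2}\rho$ in absolute value. Inserting these bounds and $\tr U^3=-2\theta T+O(N^{3/2})$ into \eqref{eq:cube} gives
\[
\tr\widetilde M^3=(-2\theta+3h)T+O(N^{3/2}\rho)=(\theta-3t)T+O(N^{3/2}\rho).
\]
Divide by $T\ge cN^2$. Clipping to $[-B,B]$ cannot increase the distance to $\theta$.
\end{proof}

\subsection{Moment Matching}

\begin{lemma}\label{lem:match}
There is an absolute constant $c_0>0$ such that, for every $J\ge3$, there are points $x_1,\dots,x_J$ and $\tilde x_1,\dots,\tilde x_J$ in $[-1,1]$ with
\[
\sum_k\tilde x_k^m-\sum_kx_k^m=\begin{cases}c_0J^{-3},&m=3,\\0,&1\le m\le J,\ m\ne3.\end{cases}
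\]
\end{lemma}

\begin{proof}[\bf Proof]
Let $C_J(x)=\cos(J\arccos x)$ be the Chebyshev polynomial, and let the $x_k$ be its roots. Put $\epsilon=c_0J^{-3}$ and $\Phi(w)=\exp(-\epsilon/(3w^3))-1$. Define
\[
q(x):=\frac1{2\pi\mathrm i}\oint_{|w|=1/J}\frac{C_J(w)-C_J(x)}{w-x}\,\Phi(w)\,dw.
\]
This is a real polynomial of degree less than $J$.

The polynomial $C_J$ is bounded by an absolute constant on $[-1,1]$ and on the disc $|w|\le3/J$. By Cauchy's estimate, $|C_J'|\le CJ$ on the disc $|w|\le2/J$. Treating $|x|\le2/J$ and $|x|>2/J$ separately, the divided difference is at most $CJ$ in absolute value for all $x\in[-1,1]$. On the contour, $|\Phi|\le c_0$ if $c_0\le1$. Hence $|q|\le Cc_0<1$ on $[-1,1]$ for small $c_0$. It follows that $C_J+q$ alternates in sign at the $J+1$ extrema of $C_J$. It therefore has $J$ roots $\tilde x_k$ in $[-1,1]$.

The function $\Phi$ is analytic away from zero and vanishes at infinity. Cauchy's formula gives $q(x)=C_J(x)\Phi(x)+O(1/x)$ as $x\to\infty$. Consequently,
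\[
\sum_k\log\frac{1-\tilde x_k/x}{1-x_k/x}=\log\Big(1+\frac{q(x)}{C_J(x)}\Big)=-\frac\epsilon{3x^3}+O(x^{-J-1}).
\]
Comparing the coefficients of $x^{-m}$ proves the claim.
\end{proof}

\subsection{Proof of Main Text Theorems}

\begin{proof}[\bf Proof of Theorem \ref{th:main}]
For $N<N_0$ the claim holds with a large enough $C$, because all quantities are bounded. Otherwise, work on $\mathcal G$ and apply Lemma \ref{lem:step} with $O=0$ and $\varepsilon=1/(2C)$. The error $e_m$ in $\theta$ after $m$ rounds satisfies
\[
e_{m+1}\le\frac{C(K_\varepsilon+r(\mu))}{\sqrt N}+\frac{e_m}2,\qquad e_0\le B.
\]
Thus $e_m\le C(1+r(\mu))/\sqrt N$ for all $m\ge\log_2N-1$. This bounds $|\widehat\theta-\theta|$. It also gives $\rho\le C(1+r(\mu))$ in the last round, which bounds $\|\widehat z-z\|_F$. Finally, $\Lambda'$ is bounded and Lipschitz, so
\begin{equation}\label{eq:ape}
|\widehat\delta-\delta|\le C|\widehat\theta-\theta|+C\|\widehat z-z\|_F/N.
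\end{equation}
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:joint}]
Work on $\mathcal G$, and consider a round that starts at $(t,b)$. Constants may now depend on $c_X$. Apply Assumption \ref{ass:2}(iii) to each coordinate vector. For every $\varepsilon>0$ there is then $K'_\varepsilon$ such that, for all large $N$ and all $b$,
\[
r(\mu-b\cdot X)\le\bar R+K'_\varepsilon+\varepsilon\sqrt N\,\|b-\beta\|.
\]
By \eqref{eq:index},
\[
\widehat z-t^+S-\beta\cdot X=\Big[\pi+\frac\varphi N(Y\one\one'+\one\one'Y)\Big]-\frac{2\varphi}NY+(\widehat z-z)+(\theta-t^+)S.
\]
The bracket has rank at most $\bar R+2$. By Lemma \ref{lem:step} and $\|S\|_F\le N$, the other terms have Frobenius norm at most $C\sqrt N\rho$. By the definition of $b^+$, the matrix $\widehat z-t^+S-b^+\cdot X$ is also within $C\sqrt N\rho$ of a matrix of rank at most $\bar R+2$. Subtracting, $(b^+-\beta)\cdot X$ is within $C\sqrt N\rho$ of a matrix of rank at most $2\bar R+4$. Assumption \ref{ass:2}(ii) gives $\|b^+-\beta\|\le C\rho/\sqrt N$. Altogether,
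\[
|t^+-\theta|+\|b^+-\beta\|\le\frac{C(K_\varepsilon+K'_\varepsilon+\bar R)}{\sqrt N}+C\varepsilon\big(|t-\theta|+\|b-\beta\|\big),
\]
where $C$ does not depend on $\varepsilon$. Take $\varepsilon=1/(2C)$, iterate as before, and use \eqref{eq:ape}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:lower}]
We use the models \eqref{eq:centered} with $0\le\theta\le1$ and $\fn\Gamma\le1/2$. They satisfy Assumption \ref{ass:1} with $B=1$, so all constants below are absolute. They belong to $\mathcal P_{N,R}$ when $\rank\Gamma\le R-1$.

\# \underline{A bound for $W$.} We have $W=E+[\Lambda(\Gamma+\theta W^2/N)-\frac12\one\one']_{\rm off}$. Dropping $\theta W^2/N$ changes the right side by at most $\|W^2\|_F/(4N)\le\|W\|/8$ in Frobenius norm. The function $(\Lambda(x)-\frac12)/x$ has a power series with radius of convergence larger than one. By \eqref{eq:n2}, $\|\Lambda(\Gamma)-\frac12\one\one'\|\le C\|\Gamma\|$. Hence
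\begin{equation}\label{eq:W}
\|W\|\le C(\|E\|+\|\Gamma\|+1).
\end{equation}

\# \underline{The case $R<\log^4N$.} Take $\Gamma=0$. Let $Q_0$ have $\theta=0$, and let $Q_1$ have $\theta=\theta_1=c_1/\sqrt N$. Put $\xi=\theta_1\tr W^3/(6N)$. Then $\E_{Q_0}\xi=0$, and by convexity of the log moment generating function,
\[
\mathrm{KL}(Q_0\|Q_1)=\log\E_{Q_0}e^\xi\le\E_{Q_1}\xi.
\]
For $i\ne j$, the entry $(W^2)_{ij}$ does not depend on $Y_{ij}$. Conditioning on the other links,
\[
\E_{Q_1}\tr W^3=\sum_{i\ne j}\E_{Q_1}\Big[(W^2)_{ij}\Big(\Lambda\big(\theta_1(W^2)_{ij}/N\big)-\tfrac12\Big)\Big]\le\frac{\theta_1}{4N}\E_{Q_1}\|W^2\|_F^2\le C\theta_1N^2.
\]
The last step uses $\|W^2\|_F\le N\|W\|$, \eqref{eq:W} and Lemma \ref{lem:spec}. The divergence is thus at most $Cc_1^2$. For small $c_1$, Pinsker's inequality bounds the total variation distance by $1/3$.

\# \underline{The case $R\ge\log^4N$.} By \eqref{eq:W} and Lemma \ref{lem:spec}, there is $C_1\ge4$ such that the set $\mathcal Y=\{y:\|W\|\le C_1\sqrt N\}$ has probability at least $1-2e^{-N}$ under each of our models with $\|\Gamma\|\le\sqrt N$. Set
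\[
\tau=\frac1{2C_1},\qquad J=\lceil2\log_2N\rceil,\qquad\ell=\Big\lfloor\frac{R-1}J\Big\rfloor,\qquad K=\ell J,\qquad\theta_0=0,\qquad\theta_1=\frac{c_0\tau^3\ell}{J^3\sqrt N}.
\]
For large $N$, $cR/(\sqrt N\log^4N)\le\theta_1\le1$. With the points of Lemma \ref{lem:match}, let $t_{0,1},\dots,t_{0,K}$ list $\ell$ copies of each $\tau\tilde x_k/\sqrt N$. Let $t_{1,1},\dots,t_{1,K}$ list $\ell$ copies of each $\tau x_k/\sqrt N$.

For $j\in\{0,1\}$ and an $N\times K$ matrix $g$ with columns $g_k$, define $\Gamma_j(g)=\sum_kt_{j,k}g_kg_k'$. Let $\mathcal A$ be the set of $g$ with $\|g\|\le2\sqrt N$ and all squared row norms at most $4\sqrt N$. For $g\in\mathcal A$,
\[
\fn{\Gamma_j(g)}\le4\tau\le\tfrac12,\qquad\|\Gamma_j(g)\|\le\sqrt N,\qquad\rank\Gamma_j(g)\le R-1.
\]
Define $Q_j$ as the mixture over $g\in\mathcal A$ of the models \eqref{eq:centered} with parameters $(\theta_j,\Gamma_j(g))$. We take the mixing density proportional to the standard Gaussian density of $g$ times the normalizing constant of \eqref{eq:centered}. Then $Q_j(\mathcal Y)\to1$, and the normalizing constant cancels:
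\[
Q_j(y)\propto e^{\theta_j\tr W^3/(6N)}\int_{\mathcal A}\prod_k\exp\big\{-\tfrac12g_k'(\mathbb I-t_{j,k}W)g_k\big\}\,dg.
\]

For $y\in\mathcal Y$ we have $\|t_{j,k}W\|\le1/2$. The integrand is then proportional to the density of independent centered Gaussian vectors $g_k$ with covariances $(\mathbb I-t_{j,k}W)^{-1}\le2\mathbb I$. Under this law, $\mathcal A$ has probability $1-o(1)$, uniformly in $y\in\mathcal Y$. To see this, note that $\mathcal A$ is convex and symmetric, so Anderson's inequality reduces the claim to independent $\mathcal N(0,2)$ entries. Since $K\le\sqrt N$, it then follows from the standard bounds for the norm of a Gaussian matrix and for chi-squared tails.

Hence, uniformly on $\mathcal Y$, $Q_j(y)=c_{j,N}(1+o(1))w_j(y)$ for constants $c_{j,N}$, where
\[
\log w_j(y)=\frac{\theta_j\tr W^3}{6N}-\frac12\sum_k\log\det(\mathbb I-t_{j,k}W)=\frac{\theta_j\tr W^3}{6N}+\sum_{m\ge1}\frac{\tr W^m}{2m}\sum_kt_{j,k}^m.
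\]
By Lemma \ref{lem:match}, the power sums of order $m\le J$ agree for $j=0$ and $j=1$, except that $\sum_k(t_{0,k}^3-t_{1,k}^3)=\theta_1/N$. This difference cancels the transitivity term exactly. The terms with $m>J$ give
\[
|\log w_0(y)-\log w_1(y)|\le KN\sum_{m>J}2^{-m}\le N^{-1/2}.
\]
So $Q_0/Q_1$ is uniformly within a factor $1+o(1)$ of a constant on $\mathcal Y$. Both measures give $\mathcal Y$ probability tending to one. The constant therefore tends to one, and the total variation distance tends to zero.

\# \underline{Conclusion.} In both cases $\theta_1\ge2a_N$ for a small absolute $c$. For any estimator, the events $\{|\widetilde\theta|<a_N\}$ and $\{|\widetilde\theta-\theta_1|<a_N\}$ are disjoint. Hence
\[
Q_0(|\widetilde\theta|\ge a_N)+Q_1(|\widetilde\theta-\theta_1|\ge a_N)\ge1-\tfrac13.
\]
One of the two terms is at least $1/3$. Each is an average of error probabilities over models in $\mathcal P_{N,R}$, which proves the theorem.
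\end{proof}

\end{document}
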